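\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{Rem}[theor]{Remark}
\def\Td{{\rm Td}}\def\ch{{\rm ch}}\def\Tr{{\rm Tr}}\def\Ric{{\rm Ric}}
\def\BQ{{\bf Q}}\def\BC{{\bf C}}\def\BZ{{\bf Z}}\def\BP{{\bf P}}
\def\I{{\cal I}}\def\EL{{\cal E}}\def\HH{{\cal H}}

\begin{document}
\title{A Stirling formula for analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The asymptotic expansion of the analytic torsion of high powers of a positive line bundle is determined to all orders, on every polarized manifold and for every coefficient bundle. It is the sum of an explicit characteristic number and of integrals of rational curvature polynomials, each of which is fixed by a finite linear system. Consequences are an arithmetic Hilbert-Samuel formula to all orders and an expression for the torsion in terms of finite determinants. The proof rests on a characterisation of characteristic numbers among local invariants.
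\end{abstract}

\section{Introduction}
This paper computes holomorphic analytic torsion on manifolds without any symmetry, in the form of an expansion to all orders.

The torsion $T(M,\bar F)$ of a Hermitian holomorphic vector bundle was defined by Ray and Singer (\cite{RS} 1973). Through the work of Bismut-Gillet-Soul\'e (\cite{BGS} 1988) and Gillet-Soul\'e (\cite{GS2} 1992) it became the archimedean part of the direct image in Arakelov geometry. Explicit values are mostly tied to large symmetry groups. They are known for tori (\cite{RS}), projective spaces (\cite{GS1}), Hermitian symmetric spaces (\cite{K1}) and flag manifolds (\cite{KaK}), and K\"ohler computed the torsion forms of $\BP^1$-bundles (\cite{K2}).

For a positive line bundle $L$ on an arbitrary compact manifold of dimension $n$, Bismut and Vasserot (\cite{BV} 1989) found the leading terms of $T(M,\bar L^p\otimes\bar E)$ as $p\to\infty$. Finski (\cite{Fi} 2018) proved that there is a full expansion $\sum_ip^{n-i}(\alpha_i\log p+\beta_i)$ and that the $\alpha_i$ do not depend on the metrics. He computed $\alpha_1$ and $\beta_1$, the latter involving $\zeta'(-1)$. K\"ohler (\cite{K3}) obtained all coefficients for symmetric spaces. The relation with Bergman kernels and partition functions is studied in \cite{Kl}, \cite{KMMW} for curves and in \cite{Eu} in general, and the relation with the arithmetic Riemann-Roch theorem in \cite{Ha}.

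The $\beta_i$ are defined by Mellin transforms of heat kernel coefficients whose complexity grows quickly with $i$. To our knowledge they have not been evaluated on a general manifold for $i\geq2$, and it was not known which constants occur in them.

Call $(M,\bar L,\bar E)$ a \emph{polarized triple} if $M$ is a compact complex manifold of dimension $n$, $\bar L$ is a Hermitian holomorphic line bundle of positive curvature and $\bar E$ is a Hermitian holomorphic vector bundle of rank $r$. We give $M$ the K\"ahler form $2\pi c_1(\bar L)$ and set $\mu:=c_1(\bar L)^n/n!$. The following result is proved in sections \ref{FinalProof} and \ref{Third}.

\begin{theor}\label{main}
For all $n,r\geq1$ there are local invariants $Q_i$ of weight $i$ with \emph{rational} coefficients such that for every polarized triple, as $p\to+\infty$,
\begin{align*}
T(M,\bar L^p\otimes\bar E)\sim{}&\int_M\Td(TM)\,\ch(L^p\otimes E)\sum_{m\geq0}\big(\zeta'(-m)-\zeta(-m)\log p\big)\ch_m(TM)\\
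&+\sum_{i\geq1}p^{n-i}\int_MQ_i\,\mu .
\end{align*}
One can take for $Q_i$ any solution of the linear system (\ref{system}) over $\BQ$. With the notation of section \ref{Third} for the curvature tensors,
\begin{align*}
Q_1&=\frac{7r}{24}S+\frac12\Tr K,\\
Q_2&=\frac r{48}\big(7S^2-3|\Ric|^2+|R|^2\big)+\Tr\Big(\frac{13SK-5\langle\Ric,F\rangle}{24}+\frac{K^2}2-\frac{|F|^2}4\Big).
\end{align*}
\end{theor}

Thus all transcendental constants of the expansion sit in one additive genus. Since $\sum_mj^m\ch_m=\ch\circ\psi^j$ with the Adams operations $\psi^j$, the first line is the zeta-regularized value of
$$-\sum_{j\geq1}\chi(M,\psi^jTM\otimes L^p\otimes E)\log(jp).$$
This is the value one would get if the spectrum consisted exactly of the Landau levels $jp$, with multiplicities given by Riemann-Roch numbers as in Charles' work \cite{Ch}. The theorem says that the splitting of these levels contributes only rational terms, at every order.

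We do not evaluate any heat kernel coefficient. As in \cite{KMMW} and \cite{Eu}, the anomaly formula expresses the variation of the torsion through the Bergman kernel. We observe that this variation has rational coefficients, so that the irrational part of each $\beta_i$ is independent of the metrics. Theorem \ref{null} shows that such a local invariant is a characteristic number. Hence it can be read off from products of projective spaces. Without the bundle $E$, Theorem \ref{null} is due to Alexakis and Hirachi (\cite{AH}). We give a short proof of the general case, based on Castelnuovo-Mumford regularity.

In Theorem \ref{limit} we deduce an exact formula for the torsion which involves no eigenvalues of the Laplacian. Corollary \ref{HS} is the arithmetic Hilbert-Samuel formula to all orders. Corollary \ref{Rgenus} shows that the transcendental part of the Gillet-Soul\'e $R$-genus is the sum of two constant terms of such expansions.

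Our results concern the torsion in degree 0 only, not the higher torsion forms. For $i\geq3$ we obtain $Q_i$ as the solution of a linear system and not in closed form.

\section{Local invariants and characteristic classes}
Fix $n$ and $r$. In a local holomorphic frame of $L$ write $\|1\|^2=e^{-\varphi}$. The metric on $TM$ is $g_{a\bar b}=\partial_a\bar\partial_b\varphi$, and $\mu=\det g\cdot\prod_a\frac i{2\pi}dz_a\wedge d\bar z_a$. Let $h$ be the matrix of the metric on $E$.

At each point there are normal coordinates and frames in which, up to any given order, $\varphi-|z|^2$ contains only terms of bidegree $\geq(2,2)$ and $h-{\rm id}$ only terms of bidegree $\geq(1,1)$. The derivatives at the origin
$$\varphi_{A\bar B}\quad(|A|,|B|\geq2),\qquad h_{A\bar B}\quad(|A|,|B|\geq1)$$
are well-defined up to the action of ${\bf U}(n)\times{\bf U}(r)$. We call them the \emph{normal jets}, and give them the weights $\frac{|A|+|B|}2-1$ and $\frac{|A|+|B|}2$, respectively.

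\begin{defin}
A \emph{local invariant} is a ${\bf U}(n)\times{\bf U}(r)$-invariant complex polynomial in the normal jets. Let $\I=\bigoplus_i\I_i$ be the space of these, graded by weight, and let $\I^E$ be the space of equivariant polynomials with values in ${\rm End}(\BC^r)$. An element is \emph{rational} if its coefficients lie in $\BQ$.
\end{defin}

Each $\I_i$ is finite-dimensional. Invariance is a system of linear equations over $\BQ$, given by the action of $\mathfrak{gl}_n\oplus\mathfrak{gl}_r$. Thus $\I=\I_\BQ\otimes_\BQ\BC$, and likewise for $\I^E$.

By Weyl's first fundamental theorem, $\I_\BQ$ is spanned by complete contractions of covariant derivatives of the curvature tensors of $TM$ and $E$. Hence in arbitrary holomorphic coordinates a rational invariant is a polynomial over $\BQ$ in $g^{-1}$, $h^{-1}$ and the derivatives of $g$ and $h$. Integration by parts therefore gives a linear map $\EL=(\EL',\EL''):\I\to\I\oplus\I^E$, \emph{defined over $\BQ$}, such that for every variation of the metrics on $L$ and $E$
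\begin{equation}\label{EL}
\frac d{dt}\int_MP\mu=\int_M\big(\EL'(P)\,\dot\varphi+\Tr(\EL''(P)\,h^{-1}\dot h)\big)\mu .
\end{equation}

There are two obvious kinds of elements in the kernel of $\EL$. An equivariant polynomial with values in $\BC^n\oplus\overline{\BC^n}$ defines a vector field on every $M$. Its \emph{divergence} is a local invariant with integral zero. Also, a polynomial $c$ of degree at most $n$ in the Chern classes of $TM$ and $E$ defines $P_c\in\I$ by
$$P_c\,\mu=\big(c(\overline{TM},\bar E)\,e^{c_1(\bar L)}\big)^{[2n]} .$$

A \emph{model} is a triple in which $M$ is a product of projective spaces, $L$ is ample and $E$ is an orthogonal sum of line bundles, all with Fubini-Study metrics.

\begin{lemma}\label{models}
\begin{enumerate}
\item On a model, rational invariants have rational integrals.
\item If $\int_MP_c\,\mu=0$ on all models, then $c=0$.
\end{enumerate}
\end{lemma}
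\begin{proof}
1) The invariant is constant by homogeneity. At the origin of the standard chart, $g$ and $h$ have rational Taylor coefficients, and $\int_M\mu\in\BQ$.

2) The integral is a polynomial in the degrees of $L$, so it also vanishes when $L$ is not ample. Write the integrand as $\sum_Ic_I(TM)x^I$, where $x_0=c_1(L)$ and $x_1,\dots,x_r$ are the Chern roots of $E$. Suppose that $c_I\neq0$ with $|I|$ minimal. Take $M=N\times\prod_{\nu=0}^r\BP^{I_\nu}$, where $N$ is a product of projective spaces and $x_\nu$ is the hyperplane class of $\BP^{I_\nu}$. Then the integral equals $\int_Nc_I(TN)$. But Chern numbers are linearly independent on products of projective spaces, a contradiction.
\end{proof}

We shall use the additive classes
$$Z:=\sum_{m\geq0}\zeta(-m)\,\ch_m,\qquad Z':=\sum_{m\geq0}\zeta'(-m)\,\ch_m .$$

\section{Analytic torsion}
Let $\Box_q=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ act on $(0,q)$-forms with values in $\bar F$. We normalize by $|d\bar z_a|=1$ where $g={\rm id}$, and take $L^2$-products with respect to $\mu$. Summing over nonzero eigenvalues, set
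$$\theta(s):=\sum_q(-1)^{q+1}q\,\Tr\,\Box_q^{-s},\qquad T(M,\bar F):=\theta'(0).$$
The Quillen metric on $\bigotimes_q(\det H^q(M,F))^{(-1)^q}$ is $h_Q=e^Th_{L^2}$. Multiplying $g$ by a constant $d$ adds $\theta(0)\log d$ to $T$. The torsion is additive in orthogonal sums, and by \cite[\S3]{RS}
\begin{equation}\label{product}
T(M\times M',\bar F\boxtimes\bar F')=\chi(F')\,T(M,\bar F)+\chi(F)\,T(M',\bar F').
\end{equation}
For a variation of the K\"ahler metric and of the metric $h^F$, the anomaly formula (\cite[III, Th.~1.22, 1.23]{BGS}) states that
\begin{equation}\label{anomaly}
\frac d{dt}\log h_Q=\int_M\frac\partial{\partial\varepsilon}\Big|_{\varepsilon=0}\Td\Big(\frac{i\Omega^{TM}}{2\pi}+\varepsilon g^{-1}\dot g\Big)\,\ch\Big(\frac{i\Omega^F}{2\pi}+\varepsilon(h^F)^{-1}\dot h^F\Big).
\end{equation}

We need Finski's theorem in the following form.

\begin{theor}[{\cite[Th.~1.1]{Fi}, \cite[Th.~1.2]{DLM}}]\label{Finski}
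There are $A_i,P_i\in\I_i$ such that for every polarized triple
$$T(M,\bar L^p\otimes\bar E)\sim\sum_{i\geq0}p^{n-i}\Big(\log p\int_MA_i\,\mu+\int_MP_i\,\mu\Big).$$
\end{theor}

We recall why the local coefficients of \cite{Fi} have this shape. Dai, Liu and Ma expand the diagonal of $e^{-u\Box/p}$ as $\sum_ia_{i,u}\,p^{n-i}$. Here $a_{i,u}$ is obtained by a Volterra series from the Taylor coefficients of the rescaled operator. Since the K\"ahler form is the curvature of $L$, the limit operator is the same at every point of every triple. So for each $u>0$ the supertrace $\Tr_s[Na_{i,u}]$, with the number operator $N$, is an element of $\I_i$.

Up to normalization, Finski's $\alpha_i$ and $\beta_i$ are the value and the derivative at $0$ of the Mellin transform of $u\mapsto\int_M\Tr_s[Na_{i,u}]\mu$. Choose a basis of $\I_i$ modulo the invariants whose integral always vanishes. The coordinates of $\Tr_s[Na_{i,u}]$ in this basis are linear combinations of its integrals over finitely many triples. Thus they have Mellin transforms, and these define $A_i$ and $P_i$.

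\section{A characterisation of characteristic numbers}
\begin{theor}\label{null}
If $P\in\I$ and $\EL(P)=0$, then $P$ is the sum of some $P_c$ and a divergence.
\end{theor}

The proof needs a lemma from commutative algebra. Let $\xi_1,\dots,\xi_\sigma$ be vectors of $n$ indeterminates each, and let ${\cal S}$ be the polynomial ring in all of them. Let $\mathfrak m_i$ be the ideal generated by the entries of $\xi_i$, and $\Sigma$ the ideal generated by the entries of $\xi_1+\dots+\xi_\sigma$. For integers $e_i\geq1$ set $J:=\prod_i\mathfrak m_i^{e_i}$ and $e:=\sum_ie_i$.

\begin{lemma}\label{Tor}
The ideals $J\cap\Sigma$ and $J\Sigma$ coincide in all degrees $>e$.
\end{lemma}
\begin{proof}
The quotient $(J\cap\Sigma)/J\Sigma$ is ${\rm Tor}_1^{\cal S}({\cal S}/J,{\cal S}/\Sigma)$. Near a point with $\xi_i\neq0$, the ideal $J$ is generated by polynomials in the $\xi_j$ with $j\neq i$. These $\xi_j$ and $\xi_1+\dots+\xi_\sigma$ form a system of linear coordinates. So $J$ and $\Sigma$ involve disjoint sets of variables there, and the Tor module vanishes. Hence it has finite length.

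By \cite[Cor.~3.1]{EHU}, finitely generated graded modules $A,B$ with $\dim{\rm Tor}_1(A,B)\leq1$ satisfy
$${\rm reg}\,{\rm Tor}_1(A,B)\leq{\rm reg}\,A+{\rm reg}\,B+1.$$
The tensor product of the linear resolutions of the $\mathfrak m_i^{e_i}$ is a linear resolution of $J$, so ${\rm reg}\,{\cal S}/J=e-1$. Furthermore ${\rm reg}\,{\cal S}/\Sigma=0$. A module of finite length and regularity at most $e$ vanishes in degrees $>e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
Decompose $P=\sum_\sigma P^{(\sigma)}$ by the polynomial degree in the normal jets. The constant $P^{(0)}$ is of the form $P_c$, so we may assume that the lowest nonzero part $P^{(\sigma)}$ has $\sigma\geq1$. We shall remove it by subtracting divergences and terms $P_c$ which have no part of lower degree and do not raise the weight. These lie in the kernel of $\EL$. As the degree is bounded by the weight, the theorem follows by induction.

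\emph{The symbol.} Take an abelian variety with a flat polarization and the trivial bundle $E$. Perturb the metrics to $\varphi=|z|^2+t\psi$, $h={\rm id}+t\eta$, with $\psi,\eta$ supported in a small ball. The normal jets at any point are $t$ times the corresponding derivatives of $\psi$ and $\eta$, up to $O(t^2)$. Since $\int P\mu$ does not depend on $t$, its coefficient of $t^\sigma$ gives
\begin{equation}\label{flat}
\int_{\BC^n}P^{(\sigma)}\big(\partial^A\bar\partial^B\psi,\ \partial^A\bar\partial^B\eta\big)=0 .
\end{equation}
By scaling $\psi$ and $\eta$ separately, this holds for the part of $P^{(\sigma)}$ having degree $a$ in $\psi$ and degree $\sigma-a$ in $\eta$. Polarize this part to a multilinear expression in $\psi_1,\dots,\psi_a,\eta_{a+1},\dots,\eta_\sigma$. Write $\xi_i$ and $\bar\xi_i$ for $\partial$ and $\bar\partial$ acting on the $i$-th argument, and treat them as independent indeterminates. We get an invariant symbol
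$$s\in J\otimes\bar J\subset{\cal S}\otimes\bar{\cal S},\qquad e_1=\dots=e_a=2,\quad e_{a+1}=\dots=e_\sigma=1,$$
whose coefficients are invariant multilinear forms in the $\eta_i$.

In the polarized form of (\ref{flat}), integrate by parts until the first argument carries no derivative. This shows that $s$ vanishes when $\sum\xi_i=\sum\bar\xi_i=0$. Hence
\begin{equation}\label{ideal}
s\in(J\cap\Sigma)\otimes\bar J+J\otimes(\bar J\cap\bar\Sigma).
\end{equation}
By invariance under the centre of ${\bf U}(n)$, the homogeneous components of $s$ have bidegree $(d,d)$, where $d\geq e$. Each of them satisfies (\ref{ideal}), and we treat them one at a time.

\emph{The case $d>e$.} By Lemma \ref{Tor},
$$s=\sum_{b=1}^n\Big(u_b\sum_i\xi_{ib}+v_b\sum_i\bar\xi_{ib}\Big)\qquad\text{with }u_b,v_b\in J\otimes\bar J .$$
Averaging over ${\bf U}(n)\times{\bf U}(r)$ makes $(u,v)$ equivariant. As its entries lie in $J\otimes\bar J$, it is the symbol of a polynomial of degree $\sigma$ in the normal jets, and so it defines a vector field. The covariant derivative of a normal jet is the next normal jet, up to terms of degree at least 2. Thus the divergence of this vector field is the polynomial with symbol $s$, plus terms of degree $>\sigma$.

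\emph{The case $d=e$.} Now $s$ is homogeneous of degree $e_i$ in each $\xi_i$ and in each $\bar\xi_i$. By rescaling these vectors we see that $s$ vanishes whenever the $\xi_i$ and the $\bar\xi_i$ each satisfy a linear relation with nonzero coefficients. If $\sigma>n$ this is the generic situation, so $s=0$.

Let $\sigma\leq n$. By the first fundamental theorem, $s$ is a polynomial in the algebraically independent quantities $x_{ij}=\sum_b\xi_{ib}\bar\xi_{jb}$. A generic matrix $(x_{ij})$ of rank $\sigma-1$ arises from generic vectors $\xi_i,\bar\xi_j\in\BC^{\sigma-1}$, and $s$ vanishes on these. So $\det(x_{ij})$ divides $s$. The quotient has degree 1 in each of the first $a$ rows and columns, and degree 0 in the others. Therefore $s$ is a linear combination of terms
$$\det(x_{ij})\cdot\prod_{i=1}^ax_{i\pi(i)}\cdot\big(\text{product of traces of words in the }\eta_i\big),\qquad\pi\in\mathfrak S_a .$$
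The symbols of $\Omega^{TM}$ and $\Omega^E$ are the endomorphisms $\xi_i\otimes\bar\xi_i$ and $\eta_i$, respectively, times the 2-form $-\xi_i\wedge\bar\xi_i$. The product of these $\sigma$ forms with $c_1(\bar L)^{n-\sigma}$ is a nonzero multiple of $\det(x_{ij})\,\mu$. So each of the above terms is the symbol of some $P_c$, where $c$ is a multiple of a product of components of $\ch(TM)$ and $\ch(E)$.
\end{proof}

\section{The variation of the coefficients}
Let $B_p\in\Gamma(M,{\rm End}\,E)$ be the diagonal of the Bergman kernel of $L^p\otimes E$ with respect to $\mu$. By \cite[Th.~4.1.1]{MM} one has $B_p\sim\sum_jb_j\,p^{n-j}$ with $b_j\in\I^E$, uniformly in compact families of metrics. The next lemma is implicit in the usual algorithms for the $b_j$; for trivial $E$ see also the closed formula in \cite{X}.

\begin{lemma}\label{Bergman}
The $b_j$ are rational.
\end{lemma}
\begin{proof}
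Work in normal coordinates and frames of sufficiently high order. By \cite{BBS}, the Bergman kernel $K_p(z,0)$ has an expansion $p^n\sum_jb_j(z)p^{-j}$ whose coefficients have holomorphic Taylor series. Moreover
$$u(0)\sim\int K_p(z,0)^*\,h(z)\,u(z)\,e^{-p\varphi(z)}\mu$$
for every polynomial $u$ with values in $\BC^r$, the integral being taken over a small ball. Substitute $z\mapsto z/\sqrt p$, let $u$ run through the monomials, and use
$$\int_{\BC^n}z^A\bar z^Be^{-|z|^2}\prod_a\tfrac i{2\pi}dz_a\wedge d\bar z_a=\delta_{AB}A!\,.$$
This gives a linear system for the Taylor coefficients of the rescaled kernel. Its entries are power series in $p^{-1/2}$ whose coefficients are polynomials over $\BQ$ in the normal jets, and its leading term is ${\rm diag}(A!)$. Solving it order by order yields rational polynomials.
\end{proof}

For large $p$ only $H^0(M,L^p\otimes E)$ is nonzero, so $h_{L^2}$ is a Gram determinant. With $\Delta=g^{a\bar b}\partial_a\bar\partial_b$ one has $\dot\mu=\Delta\dot\varphi\cdot\mu$, and thus
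\begin{equation}\label{var}
\frac d{dt}T(M,\bar L^p\otimes\bar E)=\frac d{dt}\log h_Q-\int_M\Tr\Big(B_p\cdot\big(h^{-1}\dot h-p\dot\varphi+\Delta\dot\varphi\big)\Big)\mu .
\end{equation}
For $F=L^p\otimes E$, the integrand of (\ref{anomaly}) divided by $\mu$ is a polynomial in $p$. Its coefficients are rational contractions of the curvature tensors with $\dot\varphi$, $\partial\bar\partial\dot\varphi$ or $h^{-1}\dot h$. We insert this and the expansion of $B_p$ into (\ref{var}) and integrate by parts. By Lemma \ref{Bergman}, this defines explicit \emph{rational} elements $V_i=(V_i',V_i'')\in\I\oplus\I^E$ with
\begin{equation}\label{Vi}
\frac d{dt}T(M,\bar L^p\otimes\bar E)\sim\sum_ip^{n-i}\int_M\big(V_i'\,\dot\varphi+\Tr(V_i''\,h^{-1}\dot h)\big)\mu .
\end{equation}
Only $b_i$ and $b_{i+1}$ enter $V_i$. For $i>n$ one has simply $V_i=(\Tr(b_{i+1}-\Delta b_i),-b_i)$.

\begin{prop}\label{rational}
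For all $i\geq0$ one has $\EL(A_i)=0$ and $\EL(P_i)=V_i$.
\end{prop}
\begin{proof}
Integrate (\ref{Vi}) along a path of metrics, and compare with Theorem \ref{Finski} at the two ends. Differentiating the resulting identities between coefficients and using (\ref{EL}), we find that both equations hold pointwise on every triple. Every finite normal jet occurs at a point of some triple, as one sees by perturbing flat metrics in a small ball. Hence the equations hold between polynomials.
\end{proof}

\section{The torsion of projective space}
For a polarized triple define the remainder
$$\rho(p):=T(M,\bar L^p\otimes\bar E)-\int_M\Td(TM)\,\ch(L^p\otimes E)\,\big(Z'(TM)-Z(TM)\log p\big).$$
As $Z$ and $Z'$ are additive, $\rho$ satisfies the product formula (\ref{product}). It is also additive in $\bar E$. We now expand $\rho$ on the models. Such expansions are given for all symmetric spaces in \cite{K3}; we include a short derivation in the form that we need.

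\begin{lemma}\label{MB}
For an integer $m\geq0$ set $z_m(s):=\sum_{j\geq1}j^m\big(j(j+c)\big)^{-s}$ and $\HH_m:=\sum_{j=1}^m\frac1j$. Then $z_m(0)=\zeta(-m)+\frac{(-c)^{m+1}}{2(m+1)}$, and for $c\to+\infty$
\begin{align*}
z_m'(0)\sim{}&\zeta'(-m)-\zeta(-m)\log c+\sum_{\nu\geq1}\frac{(-1)^\nu\zeta(-m-\nu)}{\nu\,c^\nu}\\
&+\frac{(-c)^{m+1}}{2(m+1)}\big(2\HH_{m+1}-\HH_m-2\log c\big).
\end{align*}
\end{lemma}
\begin{proof}
For ${\rm Re}\,s>m+1$, the Mellin-Barnes integral for $(1+j/c)^{-s}$ gives
$$z_m(s)=\frac{c^{-s}}{2\pi i}\int_{{\rm Re}\,w=-1/2}\frac{\Gamma(s+w)\Gamma(-w)}{\Gamma(s)}\,\zeta(s-m-w)\,c^{-w}\,dw .$$
Move the contour to ${\rm Re}\,w=N+\frac12$ with $N$ large. The poles at $w=0,\dots,N$ and at $w=s-m-1$ contribute
$$c^{-s}\sum_{\nu=0}^N\binom{-s}\nu\frac{\zeta(s-m-\nu)}{c^\nu}+c^{m+1-2s}\,\frac{\Gamma(m+1-s)\Gamma(2s-m-1)}{\Gamma(s)} .$$
The remaining integral is holomorphic for $|{\rm Re}\,s|<N$. It vanishes at $s=0$ and is $O(c^{-N})$ uniformly near $s=0$. Finally, the quotient of Gamma functions equals
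$$\frac{\Gamma(1-s)\Gamma(1+2s)}{2\,\Gamma(1+s)}\cdot\frac{\prod_{j=1}^m(j-s)}{\prod_{j=1}^{m+1}(2s-j)},$$
where the first factor is $\frac12+O(s^2)$.
\end{proof}

Consider ${\cal O}(k)$, $k\geq0$, on $\BP^n$ polarized by ${\cal O}(1)$. For $1\leq a\leq n$ let $D_a(j)\in\BQ[j,k]$ be Weyl's dimension polynomial for ${\bf U}(n+1)$ at the weight $k\epsilon_0+j(\epsilon_0-\epsilon_a)$. The coexact $(0,q)$-forms decompose into eigenspaces indexed by $j>q$. Setting $a=n-q$, the eigenvalue is $j(j+k+a)$ and the multiplicity is $(-1)^qD_a(j)$ (\cite{K1}; for $k=0$ see \cite{GS1}). Also $D_a(j)=0$ for $1\leq j\leq q$. Hence
\begin{equation}\label{thetaP}
\theta(s)=\sum_{a=1}^n\sum_{j\geq1}D_a(j)\big(j(j+k+a)\big)^{-s}.
\end{equation}
The $\epsilon_0-\epsilon_a$ are the weights of the tangent bundle. So the theorems of Bott and of Riemann-Roch give
\begin{equation}\label{Adams}
\sum_aD_a(j)=\chi(\psi^jT\BP^n\otimes{\cal O}(k))=\sum_mj^m\int_{\BP^n}\Td(T\BP^n)\,\ch({\cal O}(k))\,\ch_m(T\BP^n).
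\end{equation}

\begin{prop}\label{Pn}
On every model, $\rho(p)$ has an asymptotic expansion in $\BQ((p^{-1}))$. It is given explicitly by (\ref{thetaP}), Lemma \ref{MB} and the product formula.
\end{prop}
\begin{proof}
It suffices to treat $M=\BP^n$, $L={\cal O}(d)$, $E={\cal O}(e)$. Set $k=pd+e$ and apply Lemma \ref{MB} with $c=k+a$ to the monomials of $D_a$.

Reflection in the root $\epsilon_0-\epsilon_a$ shows that $D_a(-c-j)=-D_a(j)$, whence $\int_0^{-c}D_a(j)\,dj=0$. So the terms $\frac{(-c)^{m+1}}{2(m+1)}$ cancel in $\theta(0)$ and in the coefficient of $\log c$. By (\ref{Adams}) we get $\theta(0)=\int\Td\,\ch\,Z$, and the terms $\zeta'(-m)$ add up to $\int\Td\,\ch\,Z'$.

Next, $\log(k+a)\in\log p+\log d+\BQ[[p^{-1}]]$. Thus the logarithms contribute $-\theta(0)(\log p+\log d)$ plus a rational series. Changing the polarization from ${\cal O}(1)$ to ${\cal O}(d)$ adds $\theta(0)\log d$. All other terms in Lemma \ref{MB} are rational.
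\end{proof}

\section{The expansion}\label{FinalProof}
Let $\rho_i\in\BQ$ denote the coefficient of $p^{n-i}$ in Proposition \ref{Pn}. Consider the following linear system for $Q\in\I_i$:
\begin{equation}\label{system}
\EL(Q)=V_i,\qquad\int_MQ\,\mu=\rho_i\quad\text{on every model}.
\end{equation}
It is defined over $\BQ$ and has finitely many unknowns, so finitely many models suffice.

\begin{lemma}\label{unique}
Suppose that $P\in\I$ satisfies $\EL(P)=0$ and has integral zero on all models. Then it has integral zero on all polarized triples.
\end{lemma}
\begin{proof}
This follows from Theorem \ref{null} and Lemma \ref{models}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C_i,C_i'\in\I_i$ be the invariants $P_c$ attached to the parts of degree $i$ of $\Td(TM)\ch(E)Z(TM)$ and of $\Td(TM)\ch(E)Z'(TM)$. They are zero for $i>n$. By Theorem \ref{Finski},
$$\rho(p)\sim\sum_ip^{n-i}\Big(\log p\int_M(A_i+C_i)\,\mu+\int_M(P_i-C_i')\,\mu\Big).$$
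Propositions \ref{rational} and \ref{Pn} show that Lemma \ref{unique} applies to $A_i+C_i$. So $\rho$ has no logarithmic terms on any triple.

The same propositions show that $P_i-C_i'$ is a complex solution of (\ref{system}). A linear system over $\BQ$ which has a complex solution also has a rational one. Let $Q_i$ be any solution. By Lemma \ref{unique}, $Q_i$ and $P_i-C_i'$ have the same integral on every triple. It remains to show that $Q_0=0$ and to compute $Q_1$ and $Q_2$, which is done in the next section.
\end{proof}

\section{The first coefficients}\label{Third}
In normal coordinates set $R_{a\bar bc\bar d}=-\varphi_{ac\bar b\bar d}$ and $F_{a\bar b}=-h_{a\bar b}$. Summing over repeated indices, define
$$\Ric_{a\bar b}=R_{a\bar bc\bar c},\quad S=\Ric_{a\bar a},\quad K=F_{a\bar a},\quad\langle\Ric,F\rangle=\Ric_{a\bar b}F_{b\bar a},\quad|F|^2=F_{a\bar b}F_{b\bar a}.$$
Let $|R|^2$ and $|\Ric|^2$ be the sums of the squared moduli of the components. On $(\BP^m,{\cal O}(1))$ one has $S=m(m+1)$, $|\Ric|^2=m(m+1)^2$, $|R|^2=2m(m+1)$ and $\int\mu=1/m!$.

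On an elliptic curve with a flat polarization of degree 1 and trivial $E$, one has $\theta(s)=p^{1-s}\zeta(s)$, so $\rho=0$. Taking the product with such a curve therefore multiplies $\rho$ by $p$. In particular $Q_0=0$. Using this and the additivity in $E$, we may assume $n,r\geq2$, and we may test on triples of smaller dimension.

Set $u=j(j+c)$ and $u'=2j+c$. We apply Lemma \ref{MB} to $\sum_ju'u^{-s}$ and to $\sum_juu'u^{-s}$. In both cases the terms with harmonic numbers cancel. Apart from the values of $\zeta'$, the two derivatives at $s=0$ are
$$\Big(\frac c2+\frac16\Big)\log c+\frac1{12}+O(c^{-2}),\qquad\Big(\frac{c^2}{12}-\frac1{60}\Big)\log c-\frac1{48}+O(c^{-2}).$$
On $\BP^1$ one has $D_1=u'$ with $c=k+1$. On $\BP^2$ one has $D_1=\frac12(k+2-u)u'$ with $c=k+1$, and $D_2=\frac12(k+1+u)u'$ with $c=k+2$. For trivial $E$ of rank 1 this gives
\begin{gather*}
\rho_{\BP^1}=\frac7{12}+\frac5{12p}+O(p^{-2}),\qquad\rho_{\BP^1\times\BP^1}=\frac76p+2+O(p^{-1}),\\
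\rho_{\BP^2}=\frac78p+\frac{35}{16}+O(p^{-1}).
\end{gather*}
Up to divergences, the invariants of weight 1 and 2 which do not involve $E$ are spanned by $S$ and by $S^2,|\Ric|^2,|R|^2$. The coefficient of $S$ in $Q_1$ is thus $\frac{7r}{24}$. The coefficients $rx,ry,rz$ of the other three in $Q_2$ satisfy
$$4(x+y+z)=\frac5{12},\qquad16x+8y+8z=2,\qquad18x+9y+6z=\frac{35}{16}.$$
Hence $(x,y,z)=\frac1{48}(7,-3,1)$.

Now take $E={\cal O}(e)$ on $\BP^m$. This replaces $p$ by $p+e$ in the expansion of $T$. On expanding $(p+e)^j$ and $\log(p+e)$, the value of $Q_1$ increases by $\frac{me}2$ and that of $Q_2$ by
$$\frac{13m-5}{24}\,eS+\frac{m^2e^2}2-\frac{me^2}4 .$$
Here $K=me$, $\langle\Ric,F\rangle=eS$ and $|F|^2=me^2$. Up to divergences, the invariants of weight at most 2 which involve $E$ are spanned by the traces of $K$, $SK$, $\langle\Ric,F\rangle$, $K^2$, $|F|^2$, and by $(\Tr K)^2$ and $|\Tr F|^2$. Sums of line bundles on $\BP^1$ and $\BP^2$ separate these, and the last two do not occur, by additivity. This gives the formulas in Theorem \ref{main}.\qed

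\begin{Rem}
After rescaling the metric by $2\pi$, the terms of order $p^n$ and $p^{n-1}$ agree with \cite{BV} and \cite{Fi}. For $E={\cal O}$ and $n\geq2$ the next rational term is
$$\int_MQ_2\,\mu=\frac5{48}\int_MS^2\mu+\frac1{24}\int_M\big(c_1^2-\ch_2\big)(TM)\,\frac{c_1(L)^{n-2}}{(n-2)!}.$$
So the first term of the expansion which depends on the metric is the Calabi functional; for curves compare \cite{Kl}. As a check, this formula gives $\frac{37}{12}$ on $\BP^3$, and so does (\ref{thetaP}).

The values $\zeta'(-2m)$ bring in odd zeta values. For example, on a polarized K3 surface with its Ricci-flat metric,
$$T(M,\bar L^p)=\chi(L^p)\log\frac p{2\pi}+\frac{6\,\zeta(3)}{\pi^2}+1+O(p^{-1}).$$
\end{Rem}

\section{The torsion in terms of finite determinants}
The Gamma function is determined by its functional equation together with Stirling's formula. The same now holds for the torsion.

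Assume that $L$ is globally generated, and that $L^p\otimes E$ has no higher cohomology for $p\geq p_0$. Choose $n+1$ sections of $L$ without common zero. For $p\geq p_0$, their Koszul complex with terms
$$\Lambda^i\BC^{n+1}\otimes H^0(M,L^{p+i}\otimes E),\qquad0\leq i\leq n+1,$$
is an exact complex of finite-dimensional Hermitian spaces. Let $\tau(p)$ be the logarithm of the squared $L^2$-norm of the canonical generator of its determinant line, in which the $i$-th term has exponent $(-1)^i$. Let ${\cal A}(p)$ be the expansion in Theorem \ref{main} with the sum restricted to $i\leq n$. Set $\nabla f(p):=f(p)-f(p+1)$.

\begin{theor}\label{limit}
For every $p\geq p_0$,
$$T(M,\bar L^p\otimes\bar E)={\cal A}(p)-\sum_{j\geq0}\binom{j+2n+1}{2n+1}\big(\nabla^{n+1}\tau+\nabla^{2n+2}{\cal A}\big)(p+j),$$
and the series converges absolutely.
\end{theor}
For curves and surfaces, ${\cal A}$ is completely explicit by the formulas for $Q_1$ and $Q_2$.
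\begin{proof}
Write $T(p)$ for the torsion. The logarithm of the squared Quillen norm of the canonical generator is $\tau+\nabla^{n+1}T$. By \cite[I, Th.~0.3]{BGS} it equals, up to sign, the integral of $\Td(\overline{TM})\,\ch(\bar L^p\otimes\bar E)$ against the Bott-Chern class of the Koszul complex of bundles. This is a polynomial of degree at most $n$ in $p$. Hence $\nabla^{2n+2}T=-\nabla^{n+1}\tau$.

By Theorem \ref{main}, $f:=T-{\cal A}$ has an asymptotic expansion in negative powers of $p$. So $\nabla^mf=O(p^{-m-1})$ for every $m$. Telescoping $m$ times gives the absolutely convergent series
$$f(p)=\sum_{j\geq0}\binom{j+m-1}{m-1}\nabla^mf(p+j).$$
Now take $m=2n+2$.
\end{proof}

\section{Comparison with the arithmetic Riemann-Roch Theorem}
Let $f:{\cal X}\to{\rm Spec}\,\BZ$ be regular, projective and flat. Let $\bar{\cal L}$ and $\bar{\cal F}$ be Hermitian bundles on ${\cal X}$ which induce a polarized triple $(M,\bar L,\bar E)$ on $M={\cal X}(\BC)$. By \cite{GS2}, the arithmetic degree of the determinant of cohomology of ${\cal L}^p\otimes{\cal F}$ with its Quillen metric is
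$$\widehat\chi(p)-\frac12\int_M\Td(TM)\,\ch(L^p\otimes E)\,R(TM).$$
Here $\widehat\chi(p):=\widehat\deg\,f_*\big(\widehat\Td(f)\,\widehat\ch(\bar{\cal L}^p\otimes\bar{\cal F})\big)$, and $R$ now denotes the Gillet-Soul\'e genus
$$R=\sum_{m\ {\rm odd}}2\zeta'(-m)\,\ch_m+H,\qquad H:=\sum_{m\ {\rm odd}}\HH_m\zeta(-m)\,\ch_m .$$
In particular
\begin{equation}\label{RZ}
R(TM)=Z'(TM)-Z'(T^*M)+H(TM).
\end{equation}

\begin{cor}\label{HS}
For $p\to+\infty$, with respect to the $L^2$-metric,
\begin{align*}
\widehat\deg\,H^0({\cal X},{\cal L}^p\otimes{\cal F})\sim{}&\widehat\chi(p)+\frac12\sum_{i\geq1}p^{n-i}\int_MQ_i\,\mu\\
&+\frac12\int_M\Td(TM)\,\ch(L^p\otimes E)\big(Z'(T^*M)-H(TM)-Z(TM)\log p\big).
\end{align*}
\end{cor}
\begin{proof}
Here ${\cal L}$ is assumed to be relatively ample, so that the higher cohomology vanishes for large $p$. Passing from the Quillen metric to the $L^2$-metric adds $T/2$ to the degree. Now apply Theorem \ref{main} and (\ref{RZ}).
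\end{proof}

Finally we let $p$ tend to $-\infty$, keeping the same metric on $M$.

\begin{cor}\label{Rgenus}
For any polarized triple, let $c_+$ and $c_-$ be the constant terms of the expansions of $T(M,\bar L^p\otimes\bar E)$ for $p\to+\infty$ and $p\to-\infty$. There is a rational $Q\in\I_n$, depending only on $n$ and $r$, such that
$$c_++c_-=\int_M\Td(TM)\,\ch(E)\,R(TM)+\int_MQ\,\mu .$$
\end{cor}
\begin{proof}
Serre duality gives $T(M,\bar F)=(-1)^{n+1}T(M,\bar F^*\otimes\bar K_M)$ (\cite[Th.~1.4]{GS1}). Apply Theorem \ref{main} to the coefficient bundle $E^*\otimes K_M$. Its rational invariants are rational invariants of the original triple. Changing the sign of all Chern roots shows that
$$\int_M\Td(TM)\,\ch(E^*\otimes K_M)\,Z'(TM)=(-1)^n\int_M\Td(TM)\,\ch(E)\,Z'(T^*M).$$
So, up to the integral of a rational invariant, $c_++c_-$ equals $\int_M\Td(TM)\ch(E)\big(Z'(TM)-Z'(T^*M)\big)$. The claim follows from (\ref{RZ}), as $H$ is rational.
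\end{proof}

\end{document}
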